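\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Aout}{A_{\mathrm{out}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Failure of small data scattering]{Failure of small data scattering for the Klein-Gordon equation with a short range power nonlinearity in high dimensions}
\author{Claude}
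\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L71; Secondary 35B40, 35P25}
\keywords{scattering problem, Klein-Gordon equation}

\begin{abstract}
We study complex-valued solutions of the focusing Klein-Gordon equation $(\Box+1)u=|u|^{p-1}u$ on $\R\times\R^d$. Small, smooth and rapidly decaying data have been expected to scatter whenever $p>1+2/d$. We show that this is false in all sufficiently high dimensions. For $1+2/d<p\le1+4/(d+20)$, every neighborhood of the origin in the Schwartz space contains radial, compactly supported data whose solution does not decay, even locally. Since scattering is known for $1+4/(d+2)<p<1+4/d$, the threshold for small data scattering is $1+4/d+O(d^{-2})$. For $p=1+2/d$ we show that no uniform polynomial decay estimate holds. The non-decaying part of the solution is created by a third harmonic, which is emitted at rest where the amplitude of the solution almost vanishes.
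\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of small solutions to the Cauchy problem
\begin{equation}\label{K}
\left\{
\begin{array}{l}
(\Box+1)u=|u|^{p-1}u,\qquad t\in\R,\ x\in\R^d,\\
(u,\pt_tu)|_{t=0}=(u_0,u_1),
\end{array}
\right.
\end{equation}
where $\Box=\pt_t^2-\Delta$, the unknown $u$ is complex-valued, and $1+2/d\le p<1+4/d$. Data which are small in $H^1\times L^2$ have a unique global solution in the energy space, and its energy is conserved (see \cite{GV}). We ask whether this solution disperses when the data are as small, as smooth and as well localized as we please.

We begin with what is known for the nonlinearity $\lambda|u|^{p-1}u$. Free waves decay like $t^{-d/2}$, so the potential $|u|^{p-1}$ which they generate is integrable in time exactly when $p>1+2/d$. These are called the short range powers. For $p\le1+2/d$, Glassey \cite{G} and Matsumura \cite{Ma} showed that solutions are not asymptotically free. At $p=1+2/d$ a logarithmic phase correction appears. It was established for the Cauchy problem in one dimension by Delort \cite{D} and Hayashi and Naumkin \cite{HN1}, and for the final state problem in two and three dimensions by Masaki and Segata \cite{MS2,MS3}. See \cite{MSU} for complex-valued solutions.

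In low dimensions the short range prediction is correct. We refer to Lindblad and Sogge \cite{LS} and Georgiev and Lucente \cite{GL} for global existence and decay when $d\le3$, and to Hayashi and Naumkin \cite{HN3} for the scattering operator when $d\le2$. In general dimensions, Strauss \cite{St} proved small data scattering above the exponent which bears his name. Hayashi and Naumkin \cite{HN2} extended it to
\begin{equation}\label{HN}
1+\frac4{d+2}<p<1+\frac4d,\qquad d\ge3,
\end{equation}
for small data in a weighted Sobolev space. The behavior for $p$ near $1+2/d$ is posed as an open problem in \cite{MS3}. Scattering has been expected there, the low regularity of the nonlinearity being regarded as the difficulty; see for instance \cite{CN2}. In the opposite direction, Keel and Tao \cite{KT} conjectured that for general nonlinearities of order $p$ the threshold for global existence is not $1+2/d$ in high dimensions (see also the account in \cite{Sch}).

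We show that the prediction fails for the pure power. To measure the data, set
\[
\|(u_0,u_1)\|_{m}:=\sum_{|\alpha|\le m}\big\|\langle x\rangle^m\pt_x^\alpha(u_0,u_1)\big\|_{L^2},\qquad m=1,2,\dots.
\]
These norms define the topology of the Schwartz space. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and
\[
1+\frac2d<p\le1+\frac4{d+20}.
\]
For every $m\ge1$ and $\eta>0$ there are radial $u_0,u_1\in C_c^\infty(\R^d)$ with $\|(u_0,u_1)\|_m\le\eta$, and $R_0>0$, such that the solution of \eqref{K} satisfies
\begin{equation}\label{nodecay}
\liminf_{t\to\infty}\int_{|x|\le R_0}|u(t,x)|^{p+1}dx>0 .
\end{equation}
\end{theorem}

Since $u$ is bounded in $H^1$, its local $L^2$ norm does not tend to zero either. Hence $u$ is not asymptotic in $L^2$ to a free solution, with or without a phase correction. At the critical power the same construction gives a weaker conclusion.

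\begin{theorem}\label{thm:crit}
Let $d\ge d_0$ and $p=1+2/d$. For all $m\ge1$, $\eta>0$ and $\nu>0$,
\[
\sup\big\{t^\nu\|u(t)\|_{L^\infty}\ ;\ t\ge1,\ u_0,u_1\in C_c^\infty(\R^d),\ \|(u_0,u_1)\|_m\le\eta\big\}=\infty .
\]
\end{theorem}

In particular the estimate $\|u(t)\|_{L^\infty}\le Ct^{-d/2}\|(u_0,u_1)\|_m$ for small data, which underlies the theory of modified scattering in \cite{D,HN1}, is false in high dimensions.

\begin{remark}
Let $p_*(d)$ be the infimum of those $p'$ such that, for each $p\in(p',1+4/d)$, all data in some Schwartz neighborhood of the origin scatter. Theorem \ref{thm:main} and \eqref{HN} give
\[
1+\frac4{d+20}\le p_*(d)\le1+\frac4{d+2},\qquad d\ge d_0 .
\]
\end{remark}

\begin{remark}
Equation \eqref{K} has standing waves of arbitrarily small energy. They are very wide, and they are large in $\|\cdot\|_m$ when $m>d/2$. The point of Theorem \ref{thm:main} is that no amount of decay or regularity of the data prevents a bound part from forming later.
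\end{remark}

\begin{remark}
The number $d_0$ given by the proof is large, and we have not computed it. The supports of the data grow as $\eta\to0$. We use the focusing sign and the conservation of charge, so real-valued solutions and the defocusing equation are not covered. Our solutions are global, so the theorems do not settle the conjecture of \cite{KT} on blow-up.
\end{remark}

In Section \ref{sec:outline} we reduce both theorems to a criterion for non-decay (Proposition \ref{prop:crit}) and to the existence of an approximate solution which meets it (Proposition \ref{prop:app}). These are proved in Sections \ref{sec:crit} and \ref{sec:app}, respectively.

\section{Outline of the proof of Theorems \ref{thm:main} and \ref{thm:crit}}\label{sec:outline}

We write
\[
N(z)=|z|^{p-1}z,\qquad a=\frac{d(p-1)}2,\qquad b=\frac{(d-1)(p-1)}2 .
\]
Three small absolute constants $0<\delta\ll\beta\ll\gamma\ll1$ are used. They are chosen in the order $\gamma,\beta,\delta$, each sufficiently small compared with the previous one. We take $d_0\ge40/\delta$. The assumptions of the theorems then imply
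\begin{equation}\label{range}
10(p-1)\le\delta,\qquad1\le a\le2-10(p-1).
\end{equation}

All functions depend on a large parameter $T$. Implicit constants may depend on everything except $T$, but \emph{a constant $C$ in an exponent is absolute}; in particular it does not depend on $d,p,m,\delta,\beta,\gamma$. We write $X\la X'$ if $X\lesssim T^\eta X'$ for every $\eta>0$.

Fix $K\ge4$. If $a>1$ we require $K(a-1)\ge11$, while $K$ is arbitrary if $a=1$. Put
\[
\tau_0=T^{\frac1{2m}},\quad T_0=2\tau_0\cosh6,\quad T_1=T^{1+\beta},\quad
T_2=\begin{cases}\infty,&a>1,\\T^K,&a=1,\end{cases}
\]
and define $M$ by
\begin{equation}\label{M}
M^{p-1}=T^{a-2}\log T .
\end{equation}

\subsection{A criterion for non-decay}
A solution whose energy is smaller than its charge cannot disperse. This is the familiar principle behind Q-balls \cite{C}. The next proposition applies it to a very small part of a solution.

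\begin{proposition}\label{prop:crit}
Let $A$ be a smooth radial function on $[T_0,T_1]\times\R^d$ supported in $|x|\le t$. Let $\Aout$ be a smooth radial function on $[T_1,T_2)\times\R^d$ supported in $t/10\le|x|\le t$. Suppose that
\begin{gather}
\int_{T_0}^{T_1}\|A(t)\|_{L^\infty}^{p-1}dt\le1,\qquad\|\Aout(t)\|_{L^\infty}^{p-1}\le T^{a-2+\delta}t^{-a},\label{A1}\\
\|(\Box+1)U-N(U)\|_{L^1_tL^2_x}\lesssim MT^{-1-\delta}\quad\text{for }U=A\text{ and }U=\Aout.\label{A2}
\end{gather}
Suppose also that the Cauchy data $(f_0,f_1)$ of $A-\Aout$ at $t=T_1$ are supported in $|x|\le T_1/20$ and satisfy
\begin{equation}\label{A3}
\begin{gathered}
\|f_0\|_{L^2}+T\|\nabla f_0\|_{L^2}+T\|f_1-if_0\|_{L^2}\lesssim M,\\
\|f_0\|_{L^{p+1}}^{p+1}\gtrsim M^{p+1}T^{-a}.
\end{gathered}
\end{equation}
Let $u$ be a global finite energy solution of $(\Box+1)u=N(u)$ with the same Cauchy data as $A$ at $t=T_0$. If $T$ is large, then
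\begin{equation}\label{lower}
\int_{|x|\le T^3}|u(t,x)|^{p+1}dx\ge M^2T^{-2}\qquad\text{for }10T^3\le t<T_2 .
\end{equation}
\end{proposition}

\subsection{Choice of an approximate solution}
Let $r=|x|$, $u=\eps r^{-(d-1)/2}v$ and $\kappa=\eps^{p-1}$. The equation becomes $\mathcal R(v)=0$, where
\[
\mathcal R(v):=(\pt_t^2-\pt_r^2+1+q_0r^{-2})v-\kappa r^{-b}N(v),\qquad q_0=\frac{(d-1)(d-3)}4 .
\]
We use the hyperbolic coordinates $t=\tau\cosh y$, $r=\tau\sinh y$ as in \cite{Kl,D}. For $v=\tau^{-1/2}w$ we have
\begin{equation}\label{hyp}
\tau^{1/2}\mathcal R(v)=\cL w-\kappa\tau^{-a}(\sinh y)^{-b}N(w),
\end{equation}
where
\[
\cL=\pt_\tau^2+1+\tau^{-2}(-\pt_y^2+q(y)),\qquad q(y)=\frac14+\frac{q_0}{\sinh^2y}.
\]
Define $y_0>0$ by $\cosh y_0=3$, and put
\begin{equation}\label{P}
Y=y-y_0,\qquad\mu=T^{-1/3},\qquad P(\tau,y)=Y^2+\mu^4+i(\tau^{-1}-\mu Y).
\end{equation}
Note that $2i\pt_\tau P=\tau^{-2}\pt_y^2P$, which is the leading part of the equation $\cL(e^{i\tau}P)=0$. Near $y=y_0$ our approximate solution will be close to
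\[
w=e^{i\tau}P+\theta e^{-i\tau}\overline P,\qquad\theta=T^{-5}.
\]

Let us explain this choice. The nonlinearity produces the third harmonic $\theta|P|^{p-3}P^3e^{3i\tau}$. Higher harmonics are usually non-resonant, and can be removed as in \cite{H,MS2,MS3}. This requires their amplitudes to vary slowly in $(t,r)$. The derivatives of $P$ are bounded uniformly in $T$, and $P$ never vanishes. However, for $\tau\sim T$ it comes so close to zero on the line $\tau Y=\mu^{-1}$ that $P/|P|$ varies on the unit scale in $r$. There the third harmonic radiates. In the rest frame of the line it emits two waves of frequency $3$, that is, of rapidities $\pm y_0$. Since the line itself has rapidity $y_0$, one of these waves is at rest in the original frame.

The wave at rest fills the region $r\sim T$, and its norm in $L^2(dr)$ turns out to be comparable to
\[
\Lambda:=\theta\kappa T^{-a-4p/3}.
\]
We choose $\eps$ so that $\eps\Lambda=M$. This means $\kappa^p=T^{a-2+(p-1)(5+a+4p/3)}\log T$. By \eqref{range}, for large $T$,
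\begin{equation}\label{kappa}
T^{a-2}\le\kappa\le T^{a-2+9(p-1)}\le T^{1-p},\qquad\eps\le T^{-1},\qquad T^{-9}\le\Lambda\le T^{-5}.
\end{equation}
This is where the high dimension helps. The emitted wave is smaller than the main wave by a fixed power of $T$, but only the $(p-1)$-th power of this loss enters the potential energy.

\begin{proposition}\label{prop:app}
For large $T$ there exist $A$ and $\Aout$ which satisfy the assumptions of Proposition \ref{prop:crit} and $\|(A,\pt_tA)(T_0)\|_m\la T^{-1/2}$.
\end{proposition}

The two propositions imply Theorem \ref{thm:main}: take $T$ large and translate time by $T_0$. If $a=1$, then $M\ge T^{-d/2}$, and \eqref{lower} gives $\|u(T^K/2)\|_{L^\infty}^{p+1}\gtrsim T^{-4d-2}$. Choosing $K>(4d+2)/\nu$ and letting $T\to\infty$, we obtain Theorem \ref{thm:crit}.

\section{Proof of Proposition \ref{prop:crit}}\label{sec:crit}

Let $U$ be $A$ or $\Aout$, let $F=(\Box+1)U-N(U)$, and put $\rho=u-U$. Then
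\[
(\Box+1)\rho=N(\rho)+I,\qquad I=N(U+\rho)-N(U)-N(\rho)-F .
\]
The real differential $N'$ is H\"older continuous of order $p-1$. Hence
\begin{equation}\label{I}
|I|\lesssim|U|^{p-1}|\rho|+|F| .
\end{equation}
The energy and the charge density of $\rho$ are
\[
E=\int\Big(\frac{|\pt_t\rho|^2+|\nabla\rho|^2+|\rho|^2}2-\frac{|\rho|^{p+1}}{p+1}\Big)dx,\qquad\mathfrak q=\Im(\overline\rho\,\pt_t\rho),
\]
and they satisfy
\begin{equation}\label{cons}
E'=\Re\int I\,\pt_t\overline\rho\,dx,\qquad\pt_t\mathfrak q=\nabla\cdot\Im(\overline\rho\nabla\rho)+\Im(\overline\rho I).
\end{equation}
No extra regularity is needed for the first identity. Indeed, the energy of $u$ is constant, and its difference from $E$ can be differentiated directly, because $U$ is smooth with compact support in $x$ and $N(u)-N(\rho)\in C_tL^2_x$.

First take $U=A$. As long as $(\rho,\pt_t\rho)$ is small in $H^1\times L^2$, the square of its norm is comparable to $E$. Thus \eqref{A1}, \eqref{A2}, \eqref{I} and Gronwall's inequality give
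\begin{equation}\label{stage1}
\|(u-A,\pt_tu-\pt_tA)(T_1)\|_{H^1\times L^2}\lesssim MT^{-1-\delta}.
\end{equation}

From now on $U=\Aout$. Put $Q=\int\mathfrak q\,dx$ and $Z^2=\|\pt_t\rho-i\rho\|_{L^2}^2+\|\nabla\rho\|_{L^2}^2$. Then
\[
\mathcal H:=E-Q=\frac{Z^2}2-\frac{\|\rho\|_{L^{p+1}}^{p+1}}{p+1},\qquad|\mathcal H'|\le Z\|I\|_{L^2}.
\]
Since $M^{p+1}T^{-a}=M^2T^{-2}\log T$, it follows from \eqref{A3} and \eqref{stage1} that, for some constant $C_0$,
\[
\mathcal H(T_1)\le-2M^2T^{-2},\qquad|Q(T_1)|+\|\rho(T_1)\|_{L^2}^2\le C_0M^2 .
\]
We claim that
\begin{equation}\label{boot}
\mathcal H(t)\le-M^2T^{-2},\qquad\|\rho(t)\|_{L^2}^2\le4C_0M^2
\end{equation}
on $[T_1,T_2)$. It suffices to assume \eqref{boot} on an interval $[T_1,t]$ and to improve it there.

The Gagliardo-Nirenberg inequality and \eqref{boot} give $Z^2\lesssim M^{p+1-a}Z^a$. By \eqref{M} and $a<2$, this means $Z\la M/T$. In both cases $a>1$ and $a=1$ we have
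\begin{equation}\label{int}
\int_{T_1}^{T_2}T^{a-2+\delta}t^{-a}\log t\,dt\la T^{-1+\delta}.
\end{equation}
Hence $\int_{T_1}^t\|I\|_{L^2}\la MT^{-1+\delta}$, and $|Q(t)-Q(T_1)|\la M^2T^{-1+\delta}$. Since
\begin{equation}\label{q}
\mathfrak q=|\rho|^2+\Im\big(\overline\rho(\pt_t\rho-i\rho)\big),
\end{equation}
we get $\|\rho(t)\|_{L^2}^2\le2C_0M^2$.

To improve the bound on $\mathcal H$, we show that little of $\rho$ reaches the support of $\Aout$. Let $\chi_*$ be smooth and nondecreasing, equal to $0$ on $[0,1/20]$ and to $1$ on $[1/10,\infty)$. By \eqref{cons}, \eqref{q} and Young's inequality,
\begin{align*}
\frac d{dt}\int\chi_*\Big(\frac rt\Big)\mathfrak q\,dx
&=-\frac1t\int\chi_*'\Big(\frac rt\Big)\Big(\frac rt\mathfrak q+\Im(\overline\rho\,\pt_r\rho)\Big)dx+\int\chi_*\Im(\overline\rho I)\,dx\\
&\le Ct^{-1}Z^2+\|\rho\|_{L^2}\|I\|_{L^2}.
\end{align*}
At $t=T_1$ the integral on the left is $O(M^2T^{-2})$, by \eqref{stage1} and the support condition on $(f_0,f_1)$. Using \eqref{q} again, we obtain
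\[
\|\rho(t)\|_{L^2(|x|\ge t/10)}^2\la M^2T^{-1+\delta}\log t .
\]
Now \eqref{I}, \eqref{int} and \eqref{A2} yield $\int_{T_1}^t\|I\|_{L^2}\lesssim MT^{-1-\delta}$. Therefore $|\mathcal H(t)-\mathcal H(T_1)|\la M^2T^{-2-\delta}$, and the claim follows.

By \eqref{boot}, $\|\rho(t)\|_{L^{p+1}}^{p+1}\ge2M^2T^{-2}$. The radial Sobolev inequality gives $|\rho|\lesssim Mr^{-(d-1)/2}$. So the region $|x|\ge T^3$ contributes $O(T^{-3b}M^{p+1})=o(M^2T^{-2})$ to this integral. Finally, $u=\rho$ for $|x|\le T^3$ and $t\ge10T^3$. This proves \eqref{lower}.\qed

\section{Proof of Proposition \ref{prop:app}}\label{sec:app}

We construct an approximate solution $v=v_0+v_1+v_2$ of $\mathcal R(v)=0$ in the region
\[
\mathcal D=\{T_0\le t\le T_1\}\cup\{t\ge T_1,\ r\ge t/10\}.
\]
Here $v_0$ is the main wave, $v_1$ consists of the two emitted waves, and $v_2$ corrects their interaction. Until Section \ref{sub:end} we assume $\tau\le\tau_1:=2T^K$.

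\subsection{Preliminaries}
Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Let $J_n=[1/n,n+3]$, and let $\zeta_n$ be smooth, equal to $1$ on $J_n$ and supported in the interior of $J_{n+1}$. All cutoffs take values in $[0,1]$. Note that $1.7<y_0<1.8$.

We call an error $F(t,r)$ \emph{admissible} if $\|F\|_{L^1_tL^2_r(\mathcal D)}\lesssim\Lambda T^{-1-\delta}$, which is what \eqref{A2} requires. Either of the following conditions is sufficient:
\begin{gather}
|F|\lesssim\Lambda T^{-5/2-2\beta},\quad F\text{ is supported in }t,r\le3T_1;\label{adm1}\\
\sum_{L\text{ dyadic}}L\sup_{L\le\tau\le2L}\|\tau^{1/2}F\|_{L^2_y}\lesssim\Lambda T^{-1-\delta},\quad F\text{ is supported in }y\in J_6.\label{adm2}
\end{gather}
For \eqref{adm2}, use the Cauchy-Schwarz inequality in $t$ on each dyadic piece and $dt\,dr=\tau\,d\tau\,dy$.

A function is \emph{negligible} if it and all its derivatives are $O(T^{-n})$ for every $n$. We use asymptotic sums in the usual way. Suppose that $\phi_n$, $n\ge0$, satisfy a countable family of estimates in the sense of $\la$, with an additional factor $T^{-cn}$, $c>0$. Truncate $\sum\phi_n$ at an index which tends to infinity slowly enough with $T$. The result differs from $\sum_{j<n}\phi_j$ by a function with the same bounds as $\phi_n$, for every $n$.

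In Sections 4.1--4.3 we work on $[\tau_0,\tau_1]\times J_3$, with the weights
\[
s=\min(\tau,T),\qquad R=|Y|+s^{-1/2},\qquad D=\frac{\tau|P|}\mu,\qquad\Omega=\tau^{2/3}+\frac\tau D .
\]
The emission takes place in the set $\cK=\{D\le3T^\delta\}$. We put $\chi_0=\chi(D/T^\delta)$.

\begin{lemma}\label{lem:P}
We have $D\ge1$, and hence $\Omega\lesssim\tau$. Moreover,
\begin{gather}
R^{8/3}\lesssim Y^2+s^{-4/3}\lesssim|P|\lesssim R^{5/3},\qquad R+\mu\lesssim\Omega|P|,\label{P1}\\
\|(R+\mu)^2/P\|_{L^2(J_3)}\lesssim s^{1/6}.\label{P2}
\end{gather}
On $\cK$ we have $T^{1-\delta}\lesssim\tau\lesssim T^{1+\delta}$, $|\tau Y-\mu^{-1}|\le3T^\delta$ and $|Y|\lesssim T^{-2/3+\delta}$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Pz}
\frac{\tau P}\mu=\frac\tau T+\frac T\tau(\mu\tau Y)^2-i(\tau Y-\mu^{-1}).
\end{equation}
Either the imaginary part has modulus at least $1/(2\mu)$, or the real part is at least $\tau/T+T/(4\tau)$. This gives $D\ge1$, the assertions on $\cK$, and $|P|\gtrsim\min(\tau^{-1},T^{2/3}\tau^{-2})$. Together with $|P|\ge Y^2+\mu^4$, the last bound gives the lower bound in \eqref{P1}. The upper bound follows from $|P|\lesssim R^2+\mu R$ and $\mu\le R^{2/3}$.

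If $\tau\le T^{2/3}$, then $|P|\gtrsim(R+\mu)^2$. If $\tau\ge T^{2/3}$, then $R+\mu\lesssim|Y|+\mu$. In both cases $R+\mu\lesssim|P|^{1/2}+\mu\lesssim\Omega|P|$. It also follows that $(R+\mu)^2/|P|\lesssim1+\mu^2/|P|$. Since $|P|\gtrsim s^{-4/3}+|\tau^{-1}-\mu Y|$, we have $\|\mu^2/P\|_{L^2}\lesssim\mu^{3/2}s^{2/3}\le s^{1/6}$.
\end{proof}

For a positive weight $h$ and $*\in\{2,\infty\}$, we write $\phi\in S^*(h)$ if
\[
\sup_\tau\big\|h^{-1}\tau^{2j/3}\Omega^{-l}\pt_\tau^j\pt_y^l\phi\big\|_{L^*(J_3)}\la1\qquad\text{for all }j,l\ge0 .
\]
For $h=h(\tau)$, we write $\phi\in\cY(h)$ if
\begin{equation}\label{Y}
\phi\in S^\infty(h|P|),\qquad\pt_y\phi\in S^\infty(h(R+\mu)),\qquad\pt_y^2\phi\in S^2(hs^{1/6}).
\end{equation}
By \eqref{P1}, $P\in\cY(1)$. We call a function $e$ \emph{regular} if $|(\tau\pt_\tau)^j\pt_y^le|\la1$ for all $j,l$.

\begin{lemma}\label{lem:mult}
Let $\Psi=(\psi_1,\psi_2,\psi_3)$ satisfy $\Psi-(P,P,0)\in\cY(T^{-c})$ for some $c>0$. Let $F$ be smooth on $\{\psi_1\ne0\}\subset\C^3$ and positively homogeneous of nonnegative degree. Then $\cY(h)$ is stable under multiplication by $F(\Psi)$, by $\chi_0$, and by regular functions.
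\end{lemma}

\begin{proof}
We have $|\Psi|\sim|\psi_1|\sim|P|$. By the chain rule and \eqref{P2}, each of these multipliers $e$ satisfies
\[
e\in S^\infty(1),\qquad\pt_ye\in S^\infty((R+\mu)/|P|),\qquad\pt_y^2e\in S^2(s^{1/6}/|P|).
\]
Now apply the Leibniz rule, using \eqref{P2} once more for the term $\pt_ye\,\pt_y\phi$.
\end{proof}

As in the work of Cazenave and Naumkin \cite{CN1,CN2}, we keep the nonlinearity smooth by avoiding zeros. We therefore localize in $y$ by a factor $e^{-\Theta}$, where
\[
\Theta=(\log T)^2(1-\zeta_1(y)).
\]
This factor equals $1$ on $J_1$ and is negligible outside $J_2$. Set $q_1=2\Theta'$, $q_2=\zeta_2q+\Theta''-(\Theta')^2$, and
\[
\cP=\pt_\tau^2+2i\pt_\tau+\tau^{-2}(-\pt_y^2+q_1\pt_y+q_2),\qquad\cP_3=\cP+4i\pt_\tau-8 .
\]
The coefficients $q_1,q_2$ are real, regular and compactly supported. On $J_2$,
\begin{equation}\label{conj}
\cL(e^{i\tau-\Theta}\psi)=e^{i\tau-\Theta}\cP\psi,\qquad\cL(e^{3i\tau-\Theta}\psi)=e^{3i\tau-\Theta}\cP_3\psi .
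\end{equation}

For a regular function $W=W(y)$, let $\mathcal TW$ be the asymptotic sum $\sum\tau^{-n}W_n$, where $W_0=W$ and
\[
2i(n+1)W_{n+1}=\big(n(n+1)-\pt_y^2+q_1\pt_y+q_2\big)W_n .
\]
Then $\cP\mathcal TW$ is negligible and $\tau(\mathcal TW-W)$ is regular. Let $\psi_0=\mathcal T(Y^2-i\mu Y+\mu^4)$. Computing $W_1$, and noting that $|P|\gtrsim1$ on the support of $q_1$, we find
\begin{equation}\label{psi0}
\psi_0=P+\tau^{-1}Pe_1+\tau^{-2}e_2
\end{equation}
with regular $e_1,e_2$. In particular $\psi_0-P\in\cY(\tau^{-2/3})$.

\subsection{The linear problem}
The corrections to $P$ must be smaller than $P$ even where $P$ almost vanishes. We achieve this by adjusting three Taylor coefficients at $(\tau_1,y_0)$. Put
\[
\omega=\tau^{-1}s^{-1+\delta}.
\]

\begin{lemma}\label{lem:lin}
Let $g\in\cY(\omega)$, and assume that its extension by zero to $\tau<\tau_0$ and to $y\notin J_3$ is smooth. Then there is $\phi\in\cY(1)$ such that $\cP\phi-g$ is negligible and
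\begin{equation}\label{fine}
|\tau\pt_\tau\phi|\la1\ \text{ everywhere},\qquad
|\phi|+|\tau\pt_\tau\phi|+|Y\pt_y\phi|\la s^{-27/20}\ \text{ on }\cK .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. A forward solution.} Since $\delta\le1/30$, the source satisfies
\begin{equation}\label{src}
\|\pt_\tau^jg\|_{H^2(\R)}\la s^{-4/5}\tau^{-1-2j/3},\qquad j\ge0 .
\end{equation}
Consider any $g$ which satisfies \eqref{src} and vanishes for $\tau\le\tau_0$. Split it smoothly into pieces $g_L$ supported in $L/2\le\tau\le2L$, with $L$ dyadic. Let $\phi_L$ solve
\[
2i\pt_\tau\phi_L-\tau^{-2}\pt_y^2\phi_L=g_L\quad(y\in\R),\qquad\phi_L=0\ \text{ for }\tau\le L/2 .
\]
The operator $X=\tau^2\pt_\tau$ commutes with $2iX-\pt_y^2$. The $H^2$ energy estimate therefore bounds $X^j\phi_L$ in $H^2$, and the equation then bounds it in $H^4$. By interpolation,
\begin{equation}\label{dyad}
\|X^j\phi_L\|_{H^{2+l}}\la\min(L,T)^{-4/5}L^{4j/3+2l/3},\qquad0\le l\le2 .
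\end{equation}
Put $\widetilde\phi=\sum_L\phi_L$. There are $O(\log T)$ terms, and only those with $L\le2\tau$ contribute at time $\tau$. For $j\ge1$, $\pt_\tau^j$ is a linear combination of $\tau^{-j-n}X^n$, $1\le n\le j$. Hence, for $j\ge0$,
\begin{equation}\label{sob}
\begin{aligned}
\|\pt_\tau^j\widetilde\phi\|_{H^2}&\la\tau^{-2j/3},&
\|\pt_\tau^j\widetilde\phi\|_{H^3}&\la(1+s^{-4/5}\tau^{2/3})\tau^{-2j/3},\\
\|\pt_\tau^{j+1}\widetilde\phi\|_{H^2}&\la s^{-4/5}\tau^{-2(j+1)/3},&\quad
\|\pt_\tau^{j+1}\widetilde\phi\|_{H^1}&\la s^{-4/5}\tau^{-1-2j/3}.
\end{aligned}
\end{equation}
The last bound follows from the $H^3$ bound and the equation.

By \eqref{sob}, the remainder $\cP\widetilde\phi-g=\pt_\tau^2\widetilde\phi+\tau^{-2}(q_1\pt_y+q_2)\widetilde\phi$ satisfies \eqref{src} with an additional factor $\tau_0^{-1/5}$. For the source in the lemma, all these bounds also hold after applying $(\tau_1^{-1}\pt_y)^l$, because $\Omega\lesssim\tau_1$. We iterate and take the asymptotic sum of the successive sources. This gives a new source which satisfies \eqref{src}, and for which $\cP\widetilde\phi$ equals the original $g$ up to a negligible error. From now on $\phi_L$ and $\widetilde\phi$ refer to the new source.

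\emph{Step 2. Subtraction of a polynomial.} Let $\phi^\flat=\sum_{L\le T}\phi_L$ and $\phi^\sharp=\widetilde\phi-\phi^\flat$. Put
\[
\ell_0=\widetilde\phi(\tau_1,y_0),\qquad\ell_1=\pt_y\widetilde\phi(\tau_1,y_0),\qquad\ell_2=\tfrac12\pt_y^2\phi^\flat(\tau_1,y_0),
\]
and $\phi=\widetilde\phi-\mathcal T(\ell_0+\ell_1Y+\ell_2Y^2)$. For $L\le T$, \eqref{dyad} gives $\|\pt_y^2\phi_L\|_{H^{6/5}}\la1$. Thus $|\ell_n|\la1$, the function $\phi$ satisfies \eqref{sob} on $J_3$, and $\cP\phi-g$ is negligible. Moreover,
\begin{equation}\label{end}
|\phi(\tau_1,y_0)|+|\pt_y\phi(\tau_1,y_0)|\la T^{-4}.
\end{equation}
We claim that
\begin{equation}\label{second}
|\pt_y^2\phi|\la R^{7/10}+|\pt_y^2\phi^\sharp|,\quad
\|\pt_y^2\phi^\sharp\|_{L^2}\la T^{-4/5},\quad
\|\pt_y^2\phi^\sharp\|_{L^\infty}\la T^{-4/5}\tau^{1/3}.
\end{equation}
The last two bounds follow from \eqref{dyad}. For the first, let $L\le T$. If $L\le\tau/2$, then $\phi_L$ solves the homogeneous equation on $[\tau,\tau_1]$. Taking the Fourier transform in $y$, we get
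\[
|\pt_y^2\phi_L(\tau,y)-\pt_y^2\phi_L(\tau_1,y_0)|\lesssim\int\min(1,R|\xi|)\,\big|\widehat{\pt_y^2\phi_L}(\tau,\xi)\big|\,d\xi\la R^{7/10}.
\]
If $L>\tau/2$, then \eqref{dyad} gives $\|\pt_y^2\phi_L\|_{L^\infty}\la L^{-7/15}\lesssim R^{7/10}$ at all times. Summing over $L$ proves \eqref{second}.

\emph{Step 3. Pointwise bounds.} We show that
\begin{equation}\label{point}
|\pt_\tau^j\phi|+R|\pt_\tau^j\pt_y\phi|\la\tau^{-2j/3}R^{27/10}.
\end{equation}
Fix $(\tau,y)$ and let $R=R(\tau,y)$. By \eqref{sob} we may assume $R\le1/2$. Let $B=[y_0-R,y_0+R]$, on which $q_1=0$. For $\tau\le\tau'\le\tau_1$, the bounds \eqref{sob}, \eqref{end} and \eqref{second} give
\[
\|\phi(\tau')\|_{L^\infty(B)}\la R,\qquad\|\pt_y^2\phi(\tau')\|_{L^2(B)}\la R^{6/5}.
\]
So on $B$ the function $\phi(\tau')$ differs from its linear Taylor polynomial at $y_0$ by $\la R^{27/10}$, and their derivatives differ by $\la R^{17/10}$. To prove \eqref{point} for $j=0$ it is thus enough to show $|\mathcal I_n(\tau)|\la R^{27/10}$ for the two moments
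\[
\mathcal I_n(\tau')=R^{-1-n}\int_B(y'-y_0)^n\phi(\tau',y')\,dy',\qquad n=0,1 .
\]
By \eqref{end}, $|\mathcal I_n(\tau_1)|\la R^{27/10}$. By \eqref{sob}, $|\mathcal I_n'(\tau')|\la s^{-9/5}\le R^{27/10}$. The equation and \eqref{P1} give
\[
|\mathcal I_n''+2i\mathcal I_n'|(\tau')\la(\tau')^{-2}R^{7/10}+\omega(\tau')R^{5/3}.
\]
Since $s^{-1}\le R^2$, the integral of the right hand side over $[\tau,\tau_1]$ is $\la R^{27/10}$. This proves \eqref{point} for $j=0$.

For $j\ge1$ we interpolate, on a time interval of length $\tau^{2/3}$, between the case $j=0$ and the bound $|\pt_\tau^n\phi|+|\pt_\tau^n\pt_y\phi|\la\tau^{-2n/3}$. As $R\ge T^{-1/2}$, the loss is at most $T^{2j/n}$, and $n$ is arbitrary.

\emph{Step 4. Conclusion.} By \eqref{point}, \eqref{sob} and \eqref{P1}, the three conditions in \eqref{Y} with $h=1$ hold for $l=0,1$ and all $j$. Here we use $1+s^{-4/5}\tau^{2/3}\lesssim s^{-1/2}\tau^{2/3}$. For larger $l$ we argue by induction, differentiating the identity
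\[
\pt_y^2\phi=\tau^2(\pt_\tau^2+2i\pt_\tau)\phi-\tau^2g+q_1\pt_y\phi+q_2\phi+\text{negligible}.
\]
Indeed, $\tau^2\pt_\tau$ costs a factor $\tau^{4/3}\le\Omega^2$, and $\tau^2g\in\cY(\tau)$ with $\tau\le\Omega^2$. Hence $\phi\in\cY(1)$.

The first bound in \eqref{fine} is contained in \eqref{sob}. On $\cK$ we have $R\lesssim s^{-1/2}$, so \eqref{point} bounds $\phi$ and $Y\pt_y\phi$, and \eqref{second} gives $|\pt_y^2\phi|\la s^{-7/20}$. Finally, by the equation,
\begin{align*}
|\tau\pt_\tau\phi|&\la\tau|\pt_\tau^2\phi|+\tau^{-1}s^{-7/20}+\tau|g|\\
&\la s^{-22/15}+s^{-27/20}+s^{-11/6+\delta}\qquad\text{on }\cK.\qedhere
\end{align*}
\end{proof}

\subsection{The main wave}
We write $N'(z)w=N_1(z)w+N_2(z)\overline w$, where
\[
N_1(z)=\frac{p+1}2|z|^{p-1},\qquad N_2(z)=\frac{p-1}2|z|^{p-3}z^2,
\]
and we set
\[
V=\kappa\tau^{-a}(1-\chi(\tau/\tau_0))\,\zeta_2(y)(\sinh y)^{-b}e^{-(p-1)\Theta}.
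\]
By \eqref{range} and \eqref{kappa},
\begin{equation}\label{V}
\kappa\tau^{-a}\le T^{9(p-1)}(\tau s)^{-1}(s/T)^{2-a}\le T^{1-p}\omega .
\end{equation}

\begin{proposition}\label{prop:main}
There are $c>0$ and $\Psi=(\psi_1,\psi_2,\psi_3)$ such that $\Psi-(P,P,0)\in\cY(T^{-c})$, the functions $\psi_1-P$ and $\psi_2-P$ satisfy \eqref{fine}, and, up to negligible errors,
\begin{equation}\label{sys}
\begin{aligned}
\cP\psi_1&=VN(\psi_1),\\
\cP\psi_2&=V\big(N_1(\psi_1)\psi_2+\overline{N_2(\psi_1)}\psi_3\big),\\
\cP_3\psi_3&=V\big(N_1(\psi_1)\psi_3+(1-\chi_0)N_2(\psi_1)\psi_2\big).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Let $c=\min(p-1,1/(6m))$. We start from $\Psi=(\psi_0,\psi_0,0)$. By \eqref{psi0}, $\psi_0-P$ satisfies \eqref{fine}. Let $g_1,g_2,g_3$ be the right hand sides of \eqref{sys} minus the left hand sides, with negligible terms discarded. By Lemma \ref{lem:mult} and \eqref{V}, the following holds for $n=1$:
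\[
g_j\in\cY(T^{-cn}\omega),\qquad\operatorname{supp}g_j\subset\operatorname{supp}V,\qquad g_3=\psi_3=0\ \text{ where }D\le T^\delta .
\]
Assume this for some $n$. Lemma \ref{lem:lin} provides $\phi_1,\phi_2\in\cY(T^{-cn})$ with $\cP\phi_j-g_j$ negligible, and they satisfy \eqref{fine} with the factor $T^{-cn}$. Put $\phi_3=-g_3/8$ and replace $\Psi$ by $\Psi+(\phi_1,\phi_2,\phi_3)$.

By the mean value formula, Lemma \ref{lem:mult} and \eqref{V}, the right hand sides of \eqref{sys} change by elements of $\cY(T^{-c(n+1)}\omega)$. The only other new error is $(\cP+4i\pt_\tau)\phi_3$. It lies in the same class, since $\Omega/\tau\le\tau_0^{-1/3}+T^{-\delta}$ on the support of $\phi_3$. The support conditions persist. So the induction continues, and we take the asymptotic sum of the corrections.
\end{proof}

We define
\[
v_0=\tau^{-1/2}w_0,\qquad w_0=\zeta_2e^{-\Theta}\big(e^{i\tau}\psi_1+\theta e^{-i\tau}\overline{\psi_2}+\theta e^{3i\tau}\psi_3\big).
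\]
Note that $\tau\ge2\tau_0$ if $t\ge T_0$ and $y\in J_3$. Expand $N(w_0)$ to first order in $\theta$, which is possible since $|\psi_2|+|\psi_3|\lesssim|\psi_1|$. By \eqref{hyp}, \eqref{conj} and \eqref{sys},
\begin{equation}\label{R0}
\mathcal R(v_0)=-G+O(\theta^2\kappa\tau^{-a-1/2}),\qquad G:=\theta\tau^{-1/2}e^{3i\tau}\chi_0VN_2(\psi_1)\psi_2 .
\end{equation}
The remainder is supported in $y\in J_3$. It is admissible by \eqref{adm2}, because $\theta^2\kappa\le\Lambda T^{-3/2}$.

\subsection{The emitted waves}
Let $k_0=\sinh y_0=\sqrt8$. We use the inertial coordinates
\[
t'=\tau\cosh Y,\qquad z=\tau\sinh Y-\mu^{-1},
\]
and also
\[
\varphi_\pm=3t'\mp k_0(z+\mu^{-1}),\qquad\xi_\pm=k_0t'\mp3(z+\mu^{-1}).
\]
Thus $(\varphi_-,\xi_-)=(t,r)$ and $(\varphi_+,\xi_+)=\tau(\cosh(2y_0-y),\sinh(2y_0-y))$. These are the rest frames of the two emitted waves.

\begin{proposition}\label{prop:emit}
There are Schwartz functions $g_\pm$ independent of $T$, with $g_-\ne0$ on $(0,\infty)$ and $g_\pm=0$ on $(-\infty,0]$, and a smooth function $v_1$, such that $(\pt_t^2-\pt_r^2+1)v_1-G$ is negligible and the following hold.

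\noindent{\rm(i)} $|v_1|\lesssim\Lambda T^{-1/2+C\delta}$. For $t\le2T_1$, $v_1$ is supported in the union of the two sets $\{\pm z\ge0,\ T^{1-2\delta}\le\xi_\pm\le T^{1+2\delta}\}$. For $t\ge T_1$ and $r\ge t/10$, it is supported in $|y-2y_0|\le1/10$.

\noindent{\rm(ii)} For $0\le r\le t\le2T_1$ and $\pm z\ge4T^\delta$,
\[
v_1=e^{i\varphi_\pm}\mathcal E_\pm+O(\Lambda T^{-\frac12-\frac1{100}}),\qquad
\mathcal E_\pm:=\Lambda T^{-\frac12}e^{\pm ik_0/\mu}g_\pm\Big(\frac{\xi_\pm}{k_0T}\Big).
\]

\noindent{\rm(iii)} At $t=T_1$, with norms in $L^2(0<r<T_1/20)$,
\[
\|v_1\|+T\|\pt_rv_1\|+T\|(\pt_t-i)v_1\|\lesssim\Lambda .
\]

\noindent{\rm(iv)} For $\tau\ge T_1/20$, the function $w_1=\tau^{1/2}v_1$ satisfies, on $|y-2y_0|\le1/5$,
\[
\|w_1\|_{L^2_y}\lesssim\Lambda,\qquad\|w_1\|_{H^1_y}+\|\pt_\tau w_1\|_{H^1_y}\lesssim\Lambda T^{1+C\delta}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The source.} Write $G=\Lambda T^{-1/2}e^{3it'}\Gamma(t',z)$. On $\cK$ we have $|z|\le4T^\delta$ and $T^{1-\delta}\lesssim t'\lesssim T^{1+\delta}$. Since $\pt_{t'}=\cosh Y\,\pt_\tau-\tau^{-1}\sinh Y\,\pt_y$, Lemma \ref{lem:P} and $\Psi\in\cY(1)$ give
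\begin{equation}\label{slow}
|\pt_{t'}^j\pt_z^l\Gamma|\la T^{C\delta}T^{-(2/3-\delta)j}.
\end{equation}

Put $\varsigma=t'/T$ and $\sigma=\varsigma+\varsigma^{-1}$. On $\cK$, the quantities $Y$, $\tau-t'$ and, by \eqref{Pz}, $\tau P/\mu-(\sigma-iz)$ are $O(T^{-1/3+C\delta})$. By \eqref{fine}, $\tau(\psi_j-P)/\mu=O(T^{-1/60+C\delta})$ for $j=1,2$. All these bounds remain true after one application of $T\pt_{t'}$. Therefore
\begin{equation}\label{Gamma}
\Gamma=\chi(|\sigma-iz|/T^\delta)\,\Gamma_0+\Gamma_1,\qquad|\Gamma_1|+T|\pt_{t'}\Gamma_1|\lesssim T^{-1/60+C\delta},
\end{equation}
where $\Gamma_1$ is supported in $\cK$, $\Gamma_0=0$ for $\varsigma\le0$, and for $\varsigma>0$
\[
\Gamma_0=c_*\varsigma^{-a-p-1/2}\sigma^p\,\Phi(z/\sigma),\qquad
\Phi(z)=(1-iz)^{\frac{p+3}2}(1+iz)^{\frac{p-3}2},
\]
with $c_*=(p-1)k_0^{-b}/2$.

The function $\Phi$ is a symbol, so $\widehat\Phi(k)=\int e^{-ikz}\Phi\,dz$ is smooth for $k\ne0$ and decays rapidly with all its derivatives. For $k>0$ we deform the contour onto the cut $\{-i\xi;\ \xi\ge1\}$ and find
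\[
|\widehat\Phi(k)|=2\Big|\sin\frac{\pi(p+3)}2\Big|\int_1^\infty e^{-k\xi}(\xi-1)^{\frac{p+3}2}(\xi+1)^{\frac{p-3}2}d\xi>0 .
\]
Hence the functions
\[
g_\pm(\varsigma):=\frac1{2ik_0}\int e^{\pm ik_0z}\Gamma_0\,dz=\frac{c_*}{2ik_0}\varsigma^{-a-p-1/2}\sigma^{p+1}\widehat\Phi(\mp k_0\sigma),\qquad\varsigma>0,
\]
extended by zero, have the stated properties. By integration by parts, inserting the cutoff from \eqref{Gamma} into this oscillatory integral changes $g_\pm$ and $g_\pm'$ by $O((\sigma+T^\delta)^{-n})$ for every $n$.

\emph{Step 2. The outgoing solution.} Let $\widehat\Gamma(\lambda,z)$ be the Fourier transform in $t'$, and let $k=k(\lambda)=\sqrt{(3+\lambda)^2-1}$. Define
\begin{equation}\label{v1}
v_1=\frac{\Lambda T^{-1/2}}{2\pi}\iint e^{i(3+\lambda)t'}\frac{e^{-ik|z-z'|}}{2ik}\chi(T^{1/2}\lambda)\widehat\Gamma(\lambda,z')\,dz'd\lambda .
\end{equation}
The kernel $e^{-ik|z|}/(2ik)$ is a fundamental solution of $-\pt_z^2-k^2$. By \eqref{slow}, the frequencies $|\lambda|\ge T^{-1/2}$ contribute a negligible amount to $\Gamma$. So $(\pt_t^2-\pt_r^2+1)v_1-G$ is negligible. The bound on $|v_1|$ follows from \eqref{Gamma} and $\|\widehat\Gamma\|_{L^1_\lambda}\lesssim T^{-1/2}\|\langle T\lambda\rangle\widehat\Gamma\|_{L^2_\lambda}$.

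In \eqref{v1} we have $k'(\lambda)=3/k_0+O(T^{-1/2})$. Write out $\widehat\Gamma$ as an integral and integrate by parts in $\lambda$. This shows that $v_1$ is negligible outside the set
\[
C_1^{-1}T^{1-\delta}-C_1T^{-1/2}|z|\le t'-3|z|/k_0\le C_1T^{1+\delta}+C_1T^{-1/2}|z|
\]
for a suitable constant $C_1$, each integration gaining a factor $T^{-1/2+\delta}$. We multiply $v_1$ by a cutoff to a unit neighborhood of this set, which changes it by a negligible amount. Since $t'-3|z|/k_0=\xi_\pm/k_0+O(T^{1/3})$ for $\pm z\ge0$, we obtain (i).

\emph{Step 3. Asymptotics.} For $\pm z\ge4T^\delta$, the integral \eqref{v1} is the free wave
\begin{equation}\label{free}
\frac{\Lambda T^{-1/2}}{2\pi}\int e^{i(3+\lambda)t'\mp ikz}\alpha_\pm(\lambda)\,d\lambda,\qquad
\alpha_\pm=\frac{\chi(T^{1/2}\lambda)}{2ik}\int e^{\pm ikz'}\widehat\Gamma\,dz' .
\end{equation}
In $\alpha_\pm$ we replace $k$ by $k_0=k+O(T^{-1/2})$ and use \eqref{Gamma}. By Plancherel's theorem,
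\begin{equation}\label{alpha}
\big\|\langle T\lambda\rangle\big(\alpha_\pm(\lambda)-T\widehat g_\pm(T\lambda)\big)\big\|_{L^2}\lesssim T^{\frac12-\frac1{100}},\qquad
\|\langle T\lambda\rangle\alpha_\pm\|_{L^2}\lesssim T^{\frac12}.
\end{equation}
So we may replace $\alpha_\pm$ by $T\widehat g_\pm(T\lambda)$, at the cost of $O(T^{-1/100})$ in $L^1_\lambda$. Then we use $kz=k_0z+3\lambda z/k_0+O(\lambda^2T_1)$ and obtain (ii).

For the lower sign, the phase in \eqref{free} is $t\cosh\eta-r\sinh\eta-k/\mu$, where $3+\lambda=\cosh(y_0-\eta)$ and $|\eta|\sim|\lambda|$. Plancherel's theorem in $r$ and \eqref{alpha} give (iii).

For the upper sign, put $3+\lambda=\cosh(\eta-y_0)$ with $\eta$ close to $2y_0$. In the region considered in (iv), up to a negligible error,
\[
w_1=\Lambda T^{-1/2}\int\tau^{1/2}e^{i\tau\cosh(y-\eta)}\chi(y-\eta)\,\widetilde\alpha(\eta)\,d\eta,\qquad\widetilde\alpha=\frac k{2\pi}e^{ik/\mu}\alpha_+ .
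\]
Here $\|\widetilde\alpha\|_{L^2}\lesssim T^{1/2}$, and $\|\widetilde\alpha'\|_{L^2}\lesssim T^{3/2+C\delta}$ because $t'\lesssim T^{1+\delta}$ on the support of $\Gamma$. By van der Corput's lemma, the convolution kernel and its $\tau$-derivative have uniformly bounded Fourier transforms. This proves (iv).
\end{proof}

By \eqref{R0}, up to an admissible error,
\begin{equation}\label{S}
\mathcal R(v_0+v_1)=-S,\qquad S:=\kappa r^{-b}\big(N(v_0+v_1)-N(v_0)\big)-q_0r^{-2}v_1 .
\end{equation}

\subsection{The interaction}
The term $S$ fails to be admissible by a small power of $T$. We remove it with the help of the following lemma.

\begin{lemma}\label{lem:H}
Let $n\in\{4,5\}$, and let $g$ be smooth and supported in $\{\tau\ge\tau_*,\ y\in J_n\}$ with $\tau_*\ge1$. There is a smooth function $w=\mathcal Wg$, supported in $\{\tau\ge\tau_*,\ y\in J_{n+1}\}$, such that
\begin{gather*}
\|w(\tau)\|_{H^j}+\|\pt_\tau w(\tau)\|_{H^j}\lesssim\|g\|_{L^1_\tau H^j_y}\qquad(j=0,1),\\
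\|(\cL w-g)(\tau)\|_{L^2}\lesssim\tau^{-2}\|g\|_{L^1_\tau H^1_y}.
\end{gather*}
In particular, $\tau^{-1/2}(\cL w-g)$ is admissible if $\|g\|_{L^1_\tau H^1_y}\lesssim\tau_*\Lambda T^{-1-\delta}$.
\end{lemma}

\begin{proof}
Let $\mathcal A=-\pt_y^2+\zeta_{n+1}q\ge0$ on $L^2(\R)$, and solve $(\pt_\tau^2+1+\tau^{-2}\mathcal A)\widetilde w=g$ with zero data at $\tau_*$. The energy $\|\pt_\tau\widetilde w\|^2+\|\widetilde w\|^2+\tau^{-2}\|\mathcal A^{1/2}\widetilde w\|^2$ is nonincreasing under the homogeneous flow, and $(1+\mathcal A)^{1/2}$ commutes with the equation. This gives the first estimate for $\widetilde w$. Put $w=\zeta_n\widetilde w$. Then $\cL w-g=-\tau^{-2}[\pt_y^2,\zeta_n]\widetilde w$.
\end{proof}

\begin{proposition}\label{prop:v2}
There is a smooth function $v_2=e^{it}B_0^-+\tau^{-1/2}w_2$ on $\mathcal D$ such that $\mathcal R(v_0+v_1+v_2)$ is admissible. The function $B_0^-$ is supported in $\{T^{1-3\delta}\le r\le T^{1+3\delta},\ y\le y_0\}$, and
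\begin{equation}\label{B0}
|B_0^-|+T|\nabla_{t,r}B_0^-|\lesssim\Lambda T^{-3/2+C\gamma}.
\end{equation}
The function $w_2$ is supported in $\{\tau\ge T^{1-3\delta},\ y\in J_5\}$ and satisfies $|w_2|\le1$. For $\tau\ge T^2$ we have $\|w_2\|_{H^1_y}+\|\pt_\tau w_2\|_{H^1_y}\le1$.
\end{proposition}

\begin{proof}
We first solve
\begin{equation}\label{v2}
(\pt_t^2-\pt_r^2+1+q_0r^{-2})v_2=S
\end{equation}
up to admissible errors.

\emph{Step 1. Late times.} In $\mathcal D$, the function $g=\tau^{1/2}(1-\chi(t/T_1))S$ is supported in $|y-2y_0|\le1/10$ and $\tau\ge T_1/20$. There $|w_0|\sim1$, $|\pt_yw_0|\la1$ and $|w_1|\ll1$. So $g$ is smooth, and by Proposition \ref{prop:emit} (iv) and \eqref{kappa},
\[
\|g\|_{L^1_\tau L^2_y}\lesssim\Lambda T^{-1+C\delta},\qquad\|g\|_{L^1_\tau H^1_y}\lesssim\Lambda T^{C\delta}.
\]
Since $\delta\ll\beta$, Lemma \ref{lem:H} shows that $\tau^{-1/2}\mathcal Wg$ removes this part of $S$.

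\emph{Step 2. Fourier expansion.} It remains to treat $\chi(t/T_1)S$. On its support $r,\tau\gtrsim T^{1-2\delta}$ and $|v_0|+|v_1|\la r^{-1/2}$. Hence
\[
|S|\la(\kappa r^{-a}+r^{-2})|v_1|\lesssim\Lambda T^{-5/2+C\delta}.
\]
The region $|Y|\le2T^{-\gamma}$ has length $O(T_1T^{-\gamma})$ in $r$, so it contributes an admissible error. The rest of the support consists of two pieces, according to the sign $\pm$ of $Y$. We fix the sign and drop it from $\varphi_\pm$, $\xi_\pm$ and $\mathcal E_\pm$.

Choose a cutoff $\widetilde\chi$ supported in
\[
t\le2T_1,\qquad\pm Y\ge T^{-\gamma},\qquad\tfrac12T^{1-2\delta}\le\xi\le2T^{1+2\delta},
\]
which equals $\chi(t/T_1)$ on the piece in question and satisfies $T|\nabla\widetilde\chi|\lesssim T^{\gamma+C\delta}$. Put $\mathcal U=\tau^{-1/2}\zeta_2e^{-\Theta}\psi_1$, so that $v_0=e^{i\tau}\mathcal U(1+O(\theta))$. For $\vartheta\in\R/2\pi\mathbb Z$ define
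\[
\mathcal G(t,r,\vartheta)=\widetilde\chi\,\Big\{\kappa r^{-b}\big(N(e^{i\vartheta}\mathcal U+\mathcal E)-N(e^{i\vartheta}\mathcal U)\big)-q_0r^{-2}\mathcal E\Big\}.
\]
We use the elementary inequality
\begin{equation}\label{N'}
|N'(z+w)-N'(z)|\lesssim\min(|w|^{p-1},|z|^{p-2}|w|),\qquad z,w\in\C .
\end{equation}
Together with Proposition \ref{prop:emit} (ii), it gives
\[
\widetilde\chi S=e^{i\varphi}\mathcal G(t,r,\tau-\varphi)+O(\Lambda T^{-\frac52-\frac1{100}+C\delta}).
\]
The error is admissible by \eqref{adm1}.

On the support of $\widetilde\chi$ we have $|\psi_1|\gtrsim T^{-2\gamma}$ and $|\tau\pt_\tau\psi_1|+|\pt_y\psi_1|\la1$. Thus $T|\nabla\mathcal U|\lesssim T^{2\gamma+C\delta}|\mathcal U|$ for $y\in J_2$, while $\mathcal U$ is negligible elsewhere. By \eqref{N'}, $\mathcal G$ is Lipschitz in $(t/T,r/T,\vartheta)$ with constant $O(\Lambda T^{-5/2+3\gamma})$.

We mollify $\mathcal G$ in $(t/T,r/T)$ at scale $T^{-4\gamma}$, and take the Fej\'er mean of order $\lfloor T^{4\gamma}\rfloor$ in $\vartheta$. This changes $\mathcal G$ by $O(\Lambda T^{-5/2-\gamma}\log T)$, which is again admissible. So we may replace $\widetilde\chi S$ by
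\[
\sum_{|n|\le T^{4\gamma}}c_n(t,r)e^{i(n\tau+(1-n)\varphi)},\qquad|\nabla^jc_n|\lesssim\Lambda T^{-5/2-j+C\gamma}\quad(j\le2).
\]
For $n\ne0$, $c_n$ is supported in $y\in J_4$, because $\mathcal G$ does not depend on $\vartheta$ where $\mathcal U=0$.

\emph{Step 3. The terms $n\ne0,1$.} Let $y_*=0$ for the lower sign and $y_*=2y_0$ for the upper sign. The phase $\phi_n=n\tau+(1-n)\varphi$ satisfies $(\pt_t^2-\pt_r^2)\phi_n=n/\tau$ and
\[
1-(\pt_t\phi_n)^2+(\pt_r\phi_n)^2=2n(n-1)(\cosh(y-y_*)-1).
\]
On the support of $c_n$ we have $\sinh|y-y_*|=\xi/\tau\ge T^{-2\beta}$. Put
\[
B_n=\frac{c_n}{2n(n-1)(\cosh(y-y_*)-1)}.
\]
Then $\sum_ne^{i\phi_n}B_n=O(\Lambda T^{-5/2+C\gamma})$ removes these terms, with an error $O(\Lambda T^{-7/2+C\gamma})$ which is admissible by \eqref{adm1}.

\emph{Step 4. The term $n=1$.} Apply Lemma \ref{lem:H} to $g=\tau^{1/2}c_1e^{i\tau}$. Here $\tau_*=T^{1-3\delta}$ and $\|g\|_{L^1_\tau H^1_y}\lesssim\Lambda T^{-1+C\gamma}$, so the error is admissible.

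\emph{Step 5. The term $n=0$.} In the inertial coordinates $(\varphi,\xi)$ put
\[
B_0^\pm=\frac1{2i}\int_{-\infty}^\varphi c_0(\varphi',\xi)\,d\varphi' .
\]
This function is supported where $T^{1-3\delta}\le\xi\le T^{1+3\delta}$ and $y$ lies between $y_0$ and $y_*$. It satisfies $|\nabla^jB_0^\pm|\lesssim\Lambda T^{-3/2-j+C\gamma}$ for $j\le2$. Hence
\[
(\pt_t^2-\pt_r^2+1+q_0r^{-2})(e^{i\varphi}B_0^\pm)=e^{i\varphi}c_0+O(\Lambda T^{-7/2+C\gamma}).
\]
In the region $t\lesssim T^{5/4}$ the error has norm $O(\Lambda T^{-7/4+C\gamma})$ in $L^1_tL^2_r$. For the lower sign this is enough, since the support of $B_0^-$ meets $\mathcal D$ only for $t\le T_1$.

For the upper sign, let $w=\tau^{1/2}e^{i\varphi}B_0^+$ and $g=[\cL,\chi(\tau/T^{5/4})]w$. For $\tau\le2T^{5/4}$ we have $\|w\|_{L^2_y}\lesssim\Lambda T^{-1+C\gamma}$, because $|d\xi|\sim\tau\,dy$. Also $|\pt_y\varphi|=\xi\le T^{1+3\delta}$. It follows that
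\[
\|g\|_{L^1_\tau L^2_y}\lesssim\Lambda T^{-1+C\gamma},\qquad\|g\|_{L^1_\tau H^1_y}\lesssim\Lambda T^{C\gamma}.
\]
We use the correction $\tau^{-1/2}(\chi(\tau/T^{5/4})w-\mathcal Wg)$. Its error is admissible, by Lemma \ref{lem:H} with $\tau_*=T^{5/4}$.

\emph{Step 6. Conclusion.} Let $v_2$ be the sum of all these corrections. It solves \eqref{v2} up to an admissible error. It has the stated form and bounds, since $\Lambda\le T^{-5}$, and moreover $\|w_2\|_{L^2_y}\lesssim\Lambda T^{-1+C\gamma}$. In $\mathcal D$ we have
\begin{equation}\label{sup}
|v_0|+|v_1|+|v_2|\la r^{-1/2}.
\end{equation}
The only term not yet accounted for is therefore bounded by
\[
\kappa r^{-b}|N(v_0+v_1+v_2)-N(v_0+v_1)|\la\kappa r^{-a}\big(|B_0^-|+\tau^{-1/2}|w_2|\big).
\]
On the support of $v_2$ we have $\kappa r^{-a}\lesssim r^{-1}T^{-1+C\delta}$. So the first term is admissible by \eqref{adm1}, and the second by \eqref{adm2}. In view of \eqref{S}, the proof is complete.
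\end{proof}

\subsection{Verification of \eqref{A1}, \eqref{A2} and \eqref{A3}}\label{sub:end}
Let $v=v_0+v_1+v_2=\tau^{-1/2}w$. If $a=1$, it is already defined in $\mathcal D\cap\{t<T_2\}$.

If $a>1$, we have to extend it to all times. For $T^K\le\tau\le\tau_1$, the function $w$ is supported in $y\in J_5$ and $\|w\|_{H^1}+\|\pt_\tau w\|_{H^1}\la1$. We replace $w$ by
\[
\chi(\tau/T^K)w-\mathcal Wg,\qquad g=[\cL,\chi(\tau/T^K)]w .
\]
By Lemma \ref{lem:H} the new function is bounded by $\la1$ for all $\tau\ge T^K$. The additional error in \eqref{hyp} is supported in $\tau\ge T^K$, $y\in J_6$, and its $L^2_y$ norm is $\la\tau^{-a}$. It is admissible by \eqref{adm2}, since $K(a-1)\ge11$ and $\Lambda\ge T^{-9}$.

Let $A$ and $\Aout$ be the restrictions of $\eps r^{-(d-1)/2}v$ to $\{T_0\le t\le T_1\}$ and to $\{T_1\le t<T_2,\ r\ge t/10\}$, respectively. We extend $\Aout$ by zero to $r<t/10$. It remains smooth because $\tanh(1/6)>1/10$. Since $\mathcal R(v)$ is admissible and $\eps\Lambda=M$, we have \eqref{A2}.

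By \eqref{sup}, $|A|^{p-1}$ and $|\Aout|^{p-1}$ are $\la\kappa r^{-a}$. With \eqref{kappa} and \eqref{range}, this gives the second bound in \eqref{A1}. The function $A$ is supported in $r\ge\min(t/10,T^{1-3\delta})$. Hence
\[
\int_{T_0}^{T_1}\|A(t)\|_{L^\infty}^{p-1}dt\la\kappa+T^{-1+\beta+C\delta},
\]
which gives the first bound.

At $t=T_1$, the Cauchy data of $A-\Aout$ are those of $\eps r^{-(d-1)/2}(v_1+e^{it}B_0^-)$ in $r\le T^{1+3\delta}$, and they vanish elsewhere. Proposition \ref{prop:emit} (i) and (ii) give $\|v_1/r\|_{L^2}\lesssim\Lambda/T$ in this region. Combining this with Proposition \ref{prop:emit} (iii) and \eqref{B0}, we obtain the upper bounds in \eqref{A3}. Since $g_-$ has no positive zero, $|v|\gtrsim\Lambda T^{-1/2}$ for $T\le r\le2T$. Thus
\[
\|f_0\|_{L^{p+1}}^{p+1}\gtrsim\eps^{p+1}\int_T^{2T}r^{-b}|v|^{p+1}dr\gtrsim M^{p+1}T^{-a},
\]
and \eqref{A3} is proved.

Finally, $v=v_0$ near $t=T_0$. For $y\in J_3$, the derivatives $\pt_t$ and $\pt_r$ are combinations of $\pt_\tau$ and $\tau^{-1}\pt_y$ with smooth coefficients. Since $\Psi\in\cY(1)$ and $\Omega\lesssim\tau$, every derivative of $A$ at $t=T_0$ is $\la\eps T_0^{-d/2}$. By \eqref{kappa},
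\[
\|(A,\pt_tA)(T_0)\|_m\la\eps T_0^m\lesssim T^{-1/2}.
\]
This finishes the proof of Proposition \ref{prop:app}.\qed

\end{document}
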